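\documentclass{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Harm}{Harm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Fil}{\mathrm{F}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
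\newcommand{\cR}{\mathcal{R}}
\newcommand{\Kn}{\mathrm{K3}^{[n]}}

\begin{document}
\title{The Fourier transform for hyperk\"ahler varieties of $\Kn$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Fourier transform on the Chow ring of every projective hyperk\"ahler variety of $\Kn$-type and show that it splits this ring into a bigraded one. The transform is a Weyl element for an action of the Looijenga--Lunts--Verbitsky algebra on the Chow motive, and the graded pieces satisfy hard Lefschetz. On zero-cycles the same splitting is given by the exponential of a cycle representing the Beauville--Bogomolov class, as conjectured by Shen and Vial. These results follow from a closed formula, valid modulo rational equivalence, for all integrals of Markman's tautological classes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

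\section*{Introduction}

\subsection*{A. Abelian varieties}
On an abelian variety, the exponential of the Poincar\'e bundle is an invertible correspondence, and it splits the Chow ring into a bigraded ring \cite{Be}. The splitting comes from a decomposition of the motive \cite{DM}. A polarization lifts the Lefschetz $\mathfrak{sl}_2$ to the motive, which yields a hard Lefschetz theorem for the graded pieces \cite{Ku}. We prove the analogous statements for hyperk\"ahler varieties of $\Kn$-type.

\subsection*{B. Hyperk\"ahler fourfolds}
For a hyperk\"ahler variety $F$, Shen and Vial \cite{SV} replace the Poincar\'e bundle by a cycle $L\in\CH^2(F\times F)$ representing the Beauville--Bogomolov class. Let $l$ be its restriction to the diagonal. For $F$ of $\mathrm{K3}^{[2]}$-type they conjecture that one can achieve
\begin{equation}\label{quad}
L^2=2\Delta_F-\tfrac2{25}(l_1+l_2)L-\tfrac1{23\cdot25}(2l_1^2-23l_1l_2+2l_2^2).
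\end{equation}
They prove this for Hilbert squares of K3 surfaces and for varieties of lines on cubic fourfolds. They also show that $e^L$ splits the Chow ring in these cases, provided the cubic is very general. In higher dimension $e^L$ annihilates part of the cohomology. They conjecture that it still splits $\CH_0(F)$ \cite[Conjecture 2]{SV}, and they expect it to split the part of the Chow ring that corresponds to the subring generated by $\HH^2$.

Later results concern special families. For Hilbert schemes of K3 surfaces, Vial \cite{Vi} found a multiplicative Chow--K\"unneth decomposition and Oberdieck \cite{Ob1} lifted the N\'eron--Severi Lie algebra to the Chow ring; Negu\c t, Oberdieck and Yin \cite{NOY} related the two. For varieties of lines see \cite{FLV,Kr}. A conjectural Fourier theory for $\Kn$-type, based on hyperholomorphic bundles, is proposed in \cite{MSY}.

\subsection*{C. Hyperk\"ahler varieties of $\Kn$-type}
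Let $F$ be any projective hyperk\"ahler variety of $\Kn$-type, $n\ge2$, with Beauville--Bogomolov form $q$.

\medskip\noindent\textbf{C.1. The Fourier decomposition of the Chow ring.}

\begin{mainthm}\label{T1}
There are a Chow--K\"unneth decomposition $\h(F)=\bigoplus\h^{2k}$ and an action on $\h(F)$ of the Lie algebra object $\bigwedge^2\big(\mathbf1(1)\oplus\h^2(1)\oplus\mathbf1(-1)\big)$ which lifts the Looijenga--Lunts--Verbitsky action. The summand $\h^2$ acts by multiplication and $\bigwedge^2(\h^2(1))$ acts by derivations. A Weyl element gives a correspondence $\FF$ with $\FF\circ\FF=\Delta_F$, and the groups
\[\CH^i(F)_s:=\{\sigma\in\CH^i(F):\FF(\sigma)\in\CH^{2n-i+s}(F)\}\]
have the following properties.
\begin{enumerate}
\item[(a)] $\CH^i(F)=\bigoplus_s\CH^i(F)_s$ and $\CH^i(F)_s=\CH^i(\h^{2i-s})$.
\item[(b)] $\CH^i(F)_s\cdot\CH^j(F)_r\subseteq\CH^{i+j}(F)_{r+s}$, and this holds at the level of correspondences. Divisors and Chern classes have $s=0$.
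\item[(c)] If $D$ is a divisor with $q(D)\ne0$ and $2i-s\le2n$, then $D^{2n-2i+s}:\CH^i(F)_s\to\CH^{2n-i+s}(F)_s$ is bijective.
\end{enumerate}
\end{mainthm}

\noindent\textbf{C.2. The kernel $e^L$ and zero-cycles.} The next theorem gives the splittings predicted in \cite{SV}.

\begin{mainthm}\label{T2}
There is a symmetric cycle $L\in\CH^2(F\times F)$ representing the Beauville--Bogomolov class with the following properties.
\begin{enumerate}
\item[(a)] The subalgebra $\mathfrak s\subseteq\h(F)$ generated by $\h^2$ is a direct summand. The correspondence $e^L$ is bijective on the subring $\CH^*(\mathfrak s)$ and defines the same bigrading there as $\FF$.
\item[(b)] This subring contains $\CH^{2n}(F)=\bigoplus_{s=0}^n\CH^{2n}(F)_{2s}$, and
\[\CH^{2n}(F)_{2s}=l^{n-s}\cdot(L_*\CH^{2n}(F))^{\cdot s}\supseteq P(l,D_1,\dots,D_r)\cdot(L_*\CH^{2n}(F))^{\cdot s}\]
for every polynomial $P$ of weighted degree $2n-2s$ in $l$ and divisors. Every point $\mathsf x\in F$ satisfies
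\begin{equation}\label{point}
[\mathsf x]=\sum_{s=0}^n\frac{l^{n-s}\,(L_*[\mathsf x])^s}{s!\,a_s},\qquad a_s=\prod_{i=s}^{n-1}(23+2i).
\end{equation}
\item[(c)] If $n=2$, then $\mathfrak s=\h(F)$ and \eqref{quad} holds.
\end{enumerate}
\end{mainthm}

\noindent\textbf{C.3. Powers of $F$.} Conjecture 3 of \cite{SV} concerns the cycles on powers of $F$ obtained from $L$, divisors and Chern classes by products, projections and diagonals. It predicts that they inject into cohomology. The following extends a theorem of Yin \cite{Yin} on K3 surfaces.

\begin{mainthm}\label{T3}
This conjecture holds for $(F,L)$ if and only if $\h^2$ is finite-dimensional in the sense of Kimura.
\end{mainthm}

We do not prove that $\h^2$ is finite-dimensional. Nor do we prove that $\CH^i(F)_s=0$ for $s<0$, that $\CH^i(F)_0$ injects into cohomology, or that $L$ is independent of the choices in its construction.

\subsection*{Outline}
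Part 1 introduces a Gaussian functional and derives the three theorems from one statement, Theorem \ref{wick}: integration of tautological classes equals this functional modulo rational equivalence. In particular it vanishes outside degree $2n$, which is automatic only in cohomology. Part 2 treats degrees at most $2n$. The input is that $|K_C+\mathsf x|$ has the base point $\mathsf x$. Arinkin's autoduality turns this into an isomorphism of rigid complexes, which we deform in the spirit of Markman and Mehrotra \cite{Ma3,MM}. Part 3 treats degrees above $2n$. There we use varieties of exact triangles between moduli spaces of large dimension, a variant of Voisin's triangle varieties \cite{Vo}, and show that they have very few infinitesimal symmetries.

Some formulas are borrowed. The covariance in \eqref{gauss} is that of eigenvalue fluctuations of Gaussian Hermitian matrices. The operator $f_\xi$ is the light-cone Lorentz generator of \cite{GGRT}. The bracket \eqref{theta} is that of a lattice vertex algebra, which Joyce brought into moduli problems; see \cite{BLM}.

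\subsection*{Conventions}
We work over $\C$, with Chow groups and Chow motives over $\Q$. Let $\ft$ be a motive of dimension $22$ with a perfect symmetric pairing. A \emph{Brauer morphism} between its tensor powers is a linear combination of composites of permutations, the pairing and its inverse. The formal Brauer morphisms between two given powers form a finite-dimensional space, so left invertibility is an open condition on them. Tensor factors are called \emph{legs}. We write identities between morphisms using ``elements'' $y\in\ft$.

An object placed in degree $d$ carries the Tate twist $(-d)$. A morphism has \emph{grade} $s$ if it lowers the degree by $s$ more than its cohomological counterpart would. Scalars of nonzero grade vanish, since $\CH^s(\mathrm{pt})=0$ for $s\neq0$.

\part{The Gaussian functional and the Fourier transform}

\section{Descendents}\label{S1}

This section is purely algebraic. Let $\Lambda$ be a lattice of rank $2$ with a negative definite form $(\,,)$, and put $\fk=\Lambda_\Q\oplus\ft$. Fix $w\in\Lambda$ with $(w,w)=2-2n$, and let $H$ generate $w^\perp\cap\Lambda$.

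Consider the symmetric algebra on symbols $p_k(\xi)$ of degree $k\ge1$, linear in $\xi\in\fk$. Put $p_0(\xi)=(w,\xi)$ and view $p=\sum p_k$ and $p^\vee=\sum(-1)^kp_k$ as $\fk$-valued. The algebra $\D=\D_w$ of \emph{descendents} consists of the invariants under $p\mapsto e^cp$. It is freely generated by the components of $p$, once $p$ is \emph{normalized} by $p_1(w)=0$. For $\xi\in w^\perp$ we abbreviate $p_1(\xi)$ to $\xi$ and write $e_\xi$ for multiplication by it.

For $t\in\fk[z]$ put $p[t]=\sum p_k(t^{(k)}(0))$. A linear form $a$ on the symmetric algebra is recorded by $a(t)=a(e^{p[t]})$, which is $e^w:=e^{(w,t(0))}$ times a polynomial in $t'(0),t''(0),\dots$. Let $\partial$ be the derivation $t\mapsto t'$. The quotient $\fv_w$ by the image of $\partial$ is the graded dual of $\D$. We call its elements \emph{states} and its grading the \emph{level}.

Write $t(\zeta+\zeta^{-1})=\sum_m\hat t_m\zeta^m$ and define
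\begin{equation}\label{gauss}
\E\,e^{p[t]}=\exp\Big((w,\hat t_0)+\tfrac12\sum_{m\ge1}m(\hat t_m,\hat t_m)\Big).
\end{equation}
Let $\mu^0$ equal $(-1)^n\E$ on $\D^{2n}$ and zero in the other degrees.

\begin{prop}\label{llv}
There are Brauer operators $f_\xi$ of degree $-1$ on $\D$, linear and equivariant in $\xi\in w^\perp$, which are self-adjoint for $\mu^0(DD')$ and satisfy
\begin{equation}\label{comm}
[f_\xi,e_\eta]=(\xi,\eta)(\deg-n)+\xi\wedge\eta .
\end{equation}
Here $\xi\wedge\eta$ is the derivation induced by $\chi\mapsto(\xi,\chi)\eta-(\eta,\chi)\xi$.
\end{prop}

\begin{proof}
Put $\Phi(z)=p[\log(z-\cdot)]$, expanded for large $z$, and $X=t+\Phi$. We define the transpose of $f_\xi$ by
\[(f_\xi a)(t)=a\Big(e^{p[t]}\Res\tfrac12(\xi,X)(X',X')\Big)-\partial\big((\xi,t(0))\,a(t)\big),\]
where $\Res$ is the coefficient of $z^{-1}$. The two occurrences of $(\xi,t(0))$ cancel, because $\Res\frac12(X',X')=p[t']$. The first term commutes with $\partial$, so $f_\xi$ acts on $\fv_w$. Differentiating along $t\mapsto t+z\eta$ gives \eqref{comm}.

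For self-adjointness put $t=t_1+t_2$, $U=(\xi,t_1-t_2)$, $Y=t+2\Phi$ and $Z=\E\,e^{p[t]}$. The residues for $t_1$ and $t_2$ differ by
\[\Res\big(\tfrac18U\,(Y',Y')+\tfrac14(\xi,Y)(Y',t_1'-t_2')\big).\]
Let $z=\zeta+\zeta^{-1}$ and $R=\zeta-\zeta^{-1}$. With the weight $e^{p[t]}/Z$, the mean of $Y$ is $\hat t_0+2w\log\zeta+\sum_{k\ge1}\hat t_k(\zeta^k-\zeta^{-k})$. So the mean of $Y'$ is $m/R$ with $m$ a polynomial in $z$. The covariance of $Y'$ with itself is $4/R^4$, and with $Y$ it is $2/R-2z/R^2$. As $\dim\fk=24$, the mean of the residue above is
\[\tfrac1{32}(U_+m_+^2-U_-m_-^2)-\tfrac38(U_+-U_-)+\tfrac12(U'_++U'_-)+\tfrac12\widehat{U'}_0+\tfrac12(\xi,\hat t_0)(\partial_1-\partial_2)\log Z,\]
where $\pm$ denotes the value at $z=\pm2$. Let $\mathsf E$ be the degree operator $t_i\mapsto zt_i'$. Taking the residues of $m^2/R^2$ and $zm^2/R^2$ gives
\[(\partial_1+\partial_2)\log Z=\tfrac1{16}(m_+^2-m_-^2),\qquad\mathsf E\log Z=\tfrac18(m_+^2+m_-^2)+2n-2 .\]
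Hence, with $G_{1,2}=\frac14(U_++U_-)\pm(\xi,\frac12\hat t_0-t_{1,2}(0))$,
\[(f_\xi\otimes1-1\otimes f_\xi)Z=\partial_1(G_1Z)+\partial_2(G_2Z)+\tfrac18(\mathsf E-2n-1)\big((U_+-U_-)Z\big).\]
The $G_i$ do not involve $t_1(0)$ or $t_2(0)$. So the right side vanishes on $\D\otimes\D$ in degree $2n+1$.
\end{proof}

\begin{lem}\label{stable}
For fixed $k$ and large $n$, the form $\mu^0(H^{2n-2k}DD')$ on $\D^k$ is perfect.
\end{lem}

\begin{proof}
Extend scalars so that $(H,H)=1$, and scale $w$ to unit length as an argument of $p$. Division by $H^k$ identifies $\D^k$ with the polynomials of weighted degree at most $k$ in the remaining normalized variables $(\sqrt{2n}/H)^jp_j$. Under the weight $H^{2n}$ we have $|H|=\sqrt{2n}+\nu/\sqrt2$, where $\nu$ is asymptotically standard normal. After centering, the variables therefore converge in moments to a Gaussian family.

Along $w^\perp$ the limit has the covariance \eqref{gauss}. Along $w$, the variable attached to a polynomial $t$ tends to the centered part of $p[t]-\widehat{t'}_0\,p_1-\sqrt{-1/2}\;\widehat{zt'}_0\,\nu$. Take $t=\zeta^m+\zeta^{-m}$ with $2\le m\le j$. The odd $m$ give a positive definite covariance. The even $m$ give the matrix $(m\delta_{mm'}-2mm')$, of determinant $(1-2\sum m)\prod m\ne0$. The covariance can thus be diagonalized compatibly with the degree, and Hermite polynomials show that the limit form is perfect.
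\end{proof}

\section{From the Gaussian formula to the Fourier decomposition}

Here we deduce the theorems of the introduction from the following one, which is proved in Parts 2 and 3.

\begin{thm}\label{wick}
For $F$ of $\Kn$-type there are $\fk$ and $v\in\Lambda$ as above, and an algebra morphism $\D_v\to\h(F)$, such that:
\begin{enumerate}
\item[(i)] $p_1$ induces an isometry from the realization of $(v^\perp,-(\,,))$ to $(\HH^2(F),q)$;
\item[(ii)] $\Delta_F$ is the $2n$-th Chern class of the Chern character $-(p^\vee,p')$ on $F\times F$, and $\mathrm{ch}(T_F)=2-(p^\vee,p)$;
\item[(iii)] $\int_F=\mu^0$ on all of $\D_v$, as morphisms of Chow motives.
\end{enumerate}
\end{thm}

\begin{lem}\label{filt}
Suppose that $\D\to\h(M)$ satisfies (ii), and satisfies (iii) in degrees at most $2n$. Then the image $\Fil_k$ of $\D^{\le k}$ is a direct summand. A morphism to $\h(M)$ lands in $\Fil_k$ if and only if it pairs to zero with $\D^{<2n-k}$. The graded algebra $\mathrm{gr}^\Fil\h(M)$ is the quotient of $\D$ by the radical of $\mu^0$, and $e_\xi,f_\xi$ generate an action of $\bigwedge^2(\mathbf1(1)\oplus w^\perp\oplus\mathbf1(-1))$ on it.
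\end{lem}

\begin{proof}
Write $\Delta=\sum\pi_j$ with $\pi_j\in\D^{2n-j}\otimes\D^j$. Then $\pi_j$ kills $\D^k$ for $j>k$, so $\pi_0+\dots+\pi_k$ is a projector onto $\Fil_k$. The next two assertions follow. Self-adjoint operators preserve the radical, so $f_\xi$ descends. By \eqref{comm}, $e_H$ and $f_H$ generate an $\mathfrak{sl}_2$, and $[f_\xi,f_\eta]$ commutes with $e_H$. Having negative degree, it vanishes. Together with \eqref{comm} and equivariance, this gives the relations of the orthogonal Lie algebra.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By (iii), $\pi_j$ kills $\D^k$ for all $j\ne k$. So the $\pi_k$ are orthogonal projectors whose images $\h^{2k}$ are the images of the $\D^k$, and $\h(F)=\mathrm{gr}^\Fil\h(F)$ as algebras. This gives the action and the multiplicativity. Chern classes are descendents, and $\CH^1(F)$ injects into cohomology, so both have $s=0$. A divisor $D$ with $q(D)\neq 0$ lies in an $\mathfrak{sl}_2$-triple with the grading, by \eqref{comm}. This gives (c). The same argument in cohomology identifies the action with the usual one.

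Let $\varpi$ be the Weyl element of the triple of $H$. Let $\varrho$ be the algebra automorphism induced by the reflection of $\fk$ in $H$. They are commuting involutions, because all weights are even. Put $\FF=\varpi\circ\varrho\circ q(H)^{\deg-n}$. This is an involution exchanging $\h^{2k}$ and $\h^{4n-2k}$ up to twist, and (a) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $L\in\h^2\otimes\h^2$ be the inverse of $q$. The usual decomposition $\Sym^m\h^2=\bigoplus_jl^j\Harm^{m-2j}$ is given by Brauer projectors. In \eqref{gauss}, two legs of a harmonic tensor cannot be paired with each other. So $l^j\Harm^k$ pairs to zero with descendents of degree less than $k$, and it vanishes in $\h(F)$ when $j+k>n$. Distinct harmonic degrees are orthogonal, and $\int l^{n-k}\eta\eta'=k!\,a_k\,q(\eta,\eta')$ on $\Harm^k$. Hence $\mathfrak s=\bigoplus_{j+k\le n}l^j\Harm^k$ is a direct summand.

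The cycle $L^m$ is the inverse of the form on $\Sym^m\h^2$. It therefore maps the part of $\mathfrak s$ in $\h^{4n-2m}$ isomorphically to the part in $\h^{2m}$, and kills the other parts. This proves (a).

We have $\CH^{i}(\h^2)=0$ for $i\ge3$, since $H^{2n-2}$ is split injective on $\h^2$. So for a point $\mathsf x$ with $\theta=L_*[\mathsf x]$, restriction to $\mathsf x$ sends $\xi$ to $q(\xi,\theta)$ and kills $p_k$ for $k\ge2$. As $q(\theta,\theta)\in\CH^2(\mathrm{pt})=0$, the tensor $\theta^{\otimes s}$ is harmonic. It vanishes for $s>n$, as one sees by restricting the relation $\Harm^s=0$ to $\mathsf x$. For $s\le n$ and $D\in\D^s$, formula \eqref{gauss} gives $\int l^{n-s}\theta^sD=s!\,a_s\,D|_{\mathsf x}$. Both sides of \eqref{point} thus pair equally with all descendents, so they are equal. The rest of (b) follows from \eqref{point}, multiplicativity and the inclusion $L_*\CH^{2n}(F)\subseteq\CH^2(F)_2$.

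For $n=2$ the two identities in (c) hold in cohomology \cite[\S1]{SV}. Paired with descendents of degree at most $4$ on each factor, they become identities of Brauer morphisms with at most $8$ legs. Cohomology is faithful on these.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The projector onto $\bigwedge^{24}\h^2$ is one of the cycles in question, so the conjecture implies finite-dimensionality. Conversely, let $\ft'$ be the orthogonal complement of the divisors in $\h^2(1)$, of dimension $d$. Finite-dimensionality gives $\bigwedge^{d+1}\ft'=0$. By the second fundamental theorem of invariant theory, a homologically trivial Brauer morphism of $\ft'$ then vanishes. By Theorem \ref{wick}, the pairings of the cycles in question with descendents are such morphisms, and by (ii) they determine the cycles.
\end{proof}

\part{Integrals of degree at most $2n$}

\section{A family of moduli spaces}

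In this section we deform a finite collection of moduli spaces along with $F$. We write $\langle\,,\rangle=-(\,,)$ for the Mukai pairing, $u^2=\langle u,u\rangle$, and $n_u=u^2/2+1$.

Choose a polarization $H$ of $F$. By \cite[\S\S7, 9]{Ma2}, $\HH^2(F,\mathbb Z)$ is the orthogonal complement of a primitive vector $v$ in the Mukai lattice $\widetilde\Lambda$, and $(\widetilde\Lambda,v,\pm H)$ determines the polarized deformation type. (The orientation condition there can be met by reflecting in a vector of square $2$ orthogonal to $v$ and $H$.) Let $\Lambda$ be the saturation of $\mathbb Zv+\mathbb ZH$. Fix a finite set $W\ni v$ of primitive vectors spanning $\Lambda_\Q$, to be specified in \S\ref{end}, and then a large integer $k_0$.

\subsection{The special fiber}

\begin{lem}\label{special}
There is a twisted K3 surface with algebraic Mukai lattice $\Lambda'=\Lambda\oplus E_8(-m)$, and a stability condition whose central charge is the projection to $\Lambda_{\mathbb R}\cong\C$, such that:
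\begin{enumerate}
\item[(a)] no $u\in\Lambda'$ has $-k_0\le u^2<0$;
\item[(b)] for $w\in W$, a derived equivalence identifies the moduli space $M_w$ with a moduli space of twisted torsion-free sheaves of rank one on the members of a complete linear system of integral curves of genus $n_w$ on a K3 surface.
\end{enumerate}
\end{lem}

\begin{proof}
For $k>0$ the form $\Lambda\oplus\langle k\rangle$ is anisotropic over $\mathbb R$, hence over some $\Q_\ell$ by Hilbert reciprocity. So (a) holds for sufficiently divisible $m$. By Nikulin's theorem, $\Lambda\subset\widetilde\Lambda$ extends to a primitive embedding of $\Lambda'$. The lattice $E_8$ primitively represents every positive even integer. So each $w$ is orthogonal to an isotropic $c\in\Lambda'$ whose $E_8$-component is primitive.

Thus $\Lambda'$ is the algebraic lattice of a twisted K3 surface \cite[\S2]{Hu}. The stability condition exists since there are no $(-2)$-classes. Each $c$ gives an equivalence with another twisted K3 surface, taking $c$ to the class of a point and the stability condition to a geometric one \cite[\S7]{BM}. There $w=(0,C,\chi)$ up to shift, with $C$ primitive. A wall for $w$, or a non-integral member of $|C|$, would give an indefinite sublattice of $\Lambda'$ with Gram matrix bounded in terms of $w^2$. This contradicts (a).
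\end{proof}

By \cite{BM}, a generator of $w^\perp\cap\Lambda$ is ample on $M_w$. Thus $M_v$ is a polarized deformation of $F$.

Fix $M=M_w\to B=|C|$ on the surface $S$ of (b), with $n=n_w$, universal curve $\cC$ and universal sheaf $\cE$. Put $\lambda=\det R\Hom(E_0,\cE)^{-1}$ for some $E_0\in M$. Let $\Psi$ be the McKay equivalence from $\mathfrak S_m$-equivariant complexes on $S^m$ to complexes on $S^{[m]}$, given by pulling back to the isospectral Hilbert scheme and taking anti-invariants \cite{Ha,Krug}. It is local over $S^{(m)}$, so it applies to twisted sheaves. It turns induction into pull-push through the nested Hilbert scheme. Indeed, the structure sheaf of the nested isospectral scheme has that of the isospectral scheme as its derived direct image \cite[\S3]{Ha}.

Arinkin \cite[\S4.1, Theorem C]{Ar} shows that $\Psi(\cE^{\boxtimes m})=\mathcal Q_m\otimes\det\cO^{[m]}$, where the sheaf $\mathcal Q_m$ on $\cC^{[m]}\times_BM$ is the Abel--Jacobi pull-back of the Poincar\'e sheaf. He also shows that the Poincar\'e sheaf is the kernel of an equivalence. These statements apply \'etale locally on $B$, where the twists are trivial; compare \cite{ADM,HS}. The bundle $\lambda$ corresponds to the canonical class. So for $m=m'+k(2n-2)$:

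\smallskip
$(*)$ \emph{locally on $B$, and up to a line bundle, $R\Hom_{M/B}(\mathcal Q_{m'}\otimes\lambda^k,\mathcal Q_m)[n]$ is the structure sheaf of the derived locus $I_{Z'}^\vee\otimes\omega_C^k\cong I_Z^\vee$ in $\cC^{[m']}\times_B\cC^{[m]}$.}
\smallskip

Let $\Phi_w=R\Hom(\cE,-)$, and let $\cR_{ww'}$ be the complex on $M_w\times M_{w'}$ with fibers $R\Hom(E,E')$. Take $m=m'=1$ in $(*)$. As in \cite{ADM}, the Abel--Jacobi embedding of the $\mathbb P^{n-1}$-bundle $\cC\to S$ has normal bundle $\Omega_{\cC/S}$. Pushing its exterior powers down to $S$, we find that
\begin{equation}\label{pfun}
\text{the kernel of $\Phi_w^R\Phi_w$ has cohomology sheaves $\cO_\Delta$ in degrees $0,2,\dots,2n-2$, and no others.}
\end{equation}
The Hochschild cohomology of a twisted K3 surface is even, of dimension $22$ in degree $2$. So $\Ext^*(\cR_{ww'},\cR_{ww'})$ lives in even degrees $\ge0$ and has dimensions $1$ and $24$ in degrees $0$ and $2$.

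On $S^{2n-2}$ and on $S^{2n-1}\times S$, consider the direct images along $M$
\[K'=R\Gamma_M(\lambda^{-1}\otimes\cE^{\boxtimes2n-2}),\qquad K=R\Gamma_M(\lambda^{-1}\otimes\cE^{\boxtimes2n-1}\boxtimes\cE^\vee).\]

\begin{lem}\label{basept}
There are an equivariant sheaf $\cN$ on $S^{2n-2}$, a triangle $\cN[1-n]\to K'\to\cN[-1-n]$, and an isomorphism $K\cong\mathrm{Ind}(\cN\boxtimes\cO_\Delta)[-1-n]$. The equivariant groups $\Ext^1(\cN,\cN)$ and $\Ext^1(K,K)$ vanish.
\end{lem}

\begin{proof}
Taking base loci $Z'$ embeds the Grassmannian $G$ of pencils of $B$ in $S^{[2n-2]}$. The canonical divisors on the curves of $B$ form the flag variety $\mathrm{Fl}\to G$. The Abel--Jacobi map has excess one along $\mathrm{Fl}$. The dual of the excess bundle is the tautological line in $\HH^0(\omega_C)=T_B$, that is, $T_{\mathrm{Fl}/G}$. By $(*)$, $\Psi(K')$ is the direct image of a complex on $\mathrm{Fl}$ whose cohomology is a line bundle $\mathcal L$ in degree $n$ and $\mathcal L\otimes T_{\mathrm{Fl}/G}$ in degree $n-1$.

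We compute $\mathcal L$ on a general pencil, taking $E_0$ supported on a member $C_0$. Restriction to $Z'$ maps $\mathcal Ext^1(E_0,\cE)$ onto $\bigoplus_{\mathsf x\in Z'}\cE_{\mathsf x}$. The kernel lies over $C_0$ and has Euler characteristic $1-n$. Thus $\lambda^{-1}\otimes\bigotimes\cE_{\mathsf x}=\cO(n-1)$. The $n$-th direct image of $\cO_M$ on $B$ is $\cO(-n-1)$, so $\mathcal L$ has degree $-2$. Hence $\mathcal L\otimes T_{\mathrm{Fl}/G}$ comes from a line bundle $\Psi(\cN)$ on $G$, and we obtain the triangle. The object $\cN$ is a sheaf because $G\to S^{(2n-2)}$ is finite.

Since $\HH^0(I_{\mathsf x}^\vee\otimes\omega_C)=\HH^0(\omega_C)$, and the Abel--Jacobi map is smooth in degree $2n-1$, statement $(*)$ shows that $\Psi(K)[n+1]$ is a line bundle on
\[\Gamma=\mathrm{Fl}\times_B\cC=G\times_{S^{[2n-2]}}S^{[2n-2,2n-1]}.\]
Where $\mathsf x$ is a smooth point of $C$, the fibers of $\cE$ and $\cE^\vee$ at $\mathsf x$ cancel up to $\cO(\cC)$. So this line bundle is $\mathcal L\otimes\cO(\cC)\otimes I_{Z'}/I_Z=\mathcal L\otimes T_{\mathrm{Fl}/G}$. This gives the formula for $K$. Finally, $G\subset S^{[2n-2]}$ and $\Gamma\subset S^{[2n-1]}\times S$ are smooth Lagrangian subvarieties with $b_1=0$, so line bundles on them are rigid.
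\end{proof}

\subsection{Deformation}
We use two standard facts. A complex with $\Ext^1=0$ has at most one deformation. A triangle $A\to K\to Q$ deforms along with $K$ if $\Ext^1(A,Q)=0$.

\begin{prop}\label{deform}
Over the base $\operatorname{Spec}\C[[t_1,\dots,t_{20}]]$ of the universal polarized deformation of $M_v$, all the $M_w$ extend to smooth projective schemes and all the $\cR_{ww'}$ extend to twisted perfect complexes. Moreover:
\begin{enumerate}
\item[(a)] $\cR_{w'w}\cong\cR_{ww'}^\vee[-2]$, and the convolution of $\cR_{wv}$ and $\cR_{vw'}$ is an iterated extension of the $\cR_{ww'}[-2i]$, $0\le i<n_v$;
\item[(b)] $\cR_{vw}$ identifies $M_w$ with an open part of the moduli space \cite{Li} of simple twisted complexes on $M_v$;
\item[(c)] on the generic fiber, $c_{2n_w}(-\cR_{ww})=\Delta$ and $[T_{M_w}]=2-[\cR_{ww}|_\Delta]$.
\end{enumerate}
\end{prop}

\begin{proof}
On the special fiber, (a) and (b) follow from Serre duality and \eqref{pfun}. Let $w\ne\pm v$. The deformations of $M_v$ and $M_w$ with their $\mathbb G_m$-gerbes form a smooth formal scheme of dimension $44$. The complex $\cR_{vw}$ extends over a closed subscheme $T$ defined by $24$ equations. By (b) on the special fiber, $T$ embeds in the deformation space of $M_v$ with its gerbe.

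Convolving $\cR_{vw}$ with its dual and deforming the filtration \eqref{pfun}, we extend $\cR_{vv}$ and $\cR_{ww}$ over $T$. The determinant of $\cR_{vv}$ gives a twisted line bundle of nonzero weight on $M_v$. So the deformed gerbe is torsion and is determined by the deformed variety. Combining it with the determinant of $\cR_{vw}$, we see that $H$ extends. Thus $T$ is closed in the polarized deformation space of $M_v$. As $\dim T\ge20$, they are equal.

The polarization of $M_w$ extends for the same reason, and Grothendieck's existence theorem algebraizes everything. Convolution over $M_v$ extends the other $\cR_{ww'}$, and rigidity gives (a).

The map in (b) is \'etale by the fiberwise criterion. The scheme where $\HH^0(\cR_{ww})\ne0$ contains the diagonal and equals it on the special fiber, so it equals the diagonal. This proves (b). By duality the same holds for $\HH^2$. Then (c) follows from \cite[Lemma 4]{Ma1}, which is valid in Chow groups \cite{Bu} and is insensitive to twisting by line bundles.
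\end{proof}

From now on $M_w$ denotes the geometric generic fiber, viewed as a complex variety, and $X=M_v$. It has Picard rank one. By specialization of cycles, it suffices to prove Theorem \ref{wick} for $X$.

Normalize twisted Chern characters on each $M_w$ by $c_1(\lambda)=0$. Write $\gamma(E,E')=\mathrm{ch}\,\cR_{ww'}$, where $E$ and $E'$ name the two factors. Let $\psi^k$ be multiplication by $k^i$ on $\CH^i$.

\begin{prop}
Let $k_1+\dots+k_m=2n_w-1$ with all $k_i\ge1$. In the Chow ring of a product of spaces $M_{w_i}\ni G_i$,
\begin{equation}\label{sd}
\int_{M_w}\mathrm{td}\cdot\gamma(E,G_0)\prod_{i=1}^m\psi^{k_i}\gamma(G_i,E)=\frac12\sum_{k_i=1}\gamma(G_i,G_0)\int_{M_w}\mathrm{td}\cdot\prod_{j\ne i}\psi^{k_j}\gamma(G_j,E).
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{deform}(a) we may take all $G_i$ in $X$. Transform Lemma \ref{basept} to powers of the special fiber of $M_v$. By \eqref{pfun}, the transforms of $\cN$ and $K$ are still equivariantly rigid and have no negative self-extensions. The transforms of $K$ and $K'$ deform, since they are direct images of products of $\lambda^{-1}$ and the complexes $\cR$. Hence the triangle and the isomorphism deform, with a single deformation of $\cN$.

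So $2[K]=\mathrm{Ind}([K']\boxtimes[\cR_{vv}])$ in equivariant K-theory on the generic fiber. Restrict to the fixed locus of a permutation of cycle type $(k_i)$, take its trace, and apply Grothendieck--Riemann--Roch.
\end{proof}

\section{Solving the relations}

We now extract the motive $\fk$ and the low-degree integrals from \eqref{sd}.

In the completion of $\D_w$ put $P_k(\xi)=\sum_jk^jp_j(\xi)$. Let $\mathsf S^j$ be the span of the products $\prod P_{k_i}(\xi_i)$ with $k_i\ge1$ and $\sum k_i=j$. Put $U=P_1(w)/(w,w)$, a unit congruent to $1$ modulo degree $2$. Let $k!\,Q_k(\xi)$ be the $k$-th finite difference at $0$ of $i\mapsto P_i(\xi)U^{-i}$. Then
\begin{equation}\label{span}
Q_k=p_k+(\text{higher degree}),\quad\text{and $U^{-j}\mathsf S^j$ contains the monomials of degree $\le j$ in the $Q_k$.}
\end{equation}
In particular $\mathsf S^j$ surjects onto $\D/\D^{>j}$.

\begin{prop}\label{motive}
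There are $\fk=\Lambda_\Q\oplus\ft$ and morphisms $\D_w\to\h(M_w)$ with $\gamma(E,E')=(p^\vee,p')$. The class $p$ is obtained from $\mathrm{ch}\,\cR_{vw}$ by a fixed correspondence on $X$. The motive $\ft(-1)$ is a summand of $\h(X)$ which realizes to $H^\perp\subset\HH^2(X)$, and its only nonzero Chow group is $\CH^2$.
\end{prop}

\begin{proof}
Choose points $G_1,G_2$ of our moduli spaces whose classes span $\Lambda_\Q$, with inverse Gram matrix $\chi^{ab}$ for $(\,,)$. The classes $\gamma(G_a,E)$ define the $\Lambda$-component of $p$. Put
\[\gamma'(E,E')=\gamma(E,E')-\sum\gamma(E,G_a)\chi^{ab}\gamma(G_b,E').\]
It vanishes in codimension at most $1$, as can be checked in cohomology. Its codimension $2$ part $\gamma'_2$ represents the inverse of the form on $\Lambda^\perp$, up to sign.

Apply \eqref{sd} on $X$, with one factor $\psi^k\gamma'(G,E)$, with the factor $\gamma'(E,G_0)$, and with the other $G_i$ among $G_1,G_2$. The right side is a rational multiple of $\gamma'(G,G_0)$. Give $\gamma'_{j+1}$ the degree $j$ and use \eqref{span}. A combination of these identities reads
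\[(\pi+\nu)\circ\gamma'=c\,\gamma',\qquad\pi=\gamma_2'\cdot H^{2n-2},\]
where $\pi$ and $\nu$ are self-correspondences of $X$ and $\nu$ raises codimension. Cohomology shows that $c\ne0$. In lowest codimension we get $\pi\circ\gamma_2'=c\gamma_2'$, so $\pi/c$ is a projector. Let $\ft(-1)$ be its image, with the pairing inverse to $-\gamma'_2$. The projector kills $\CH^0$ and $\CH^1$ for cohomological reasons, and kills $\CH^{\ge3}$ because of the factor $H^{2n-2}$.

As $\nu$ is nilpotent, $\gamma'=(c-\nu)^{-1}b$ on $X\times M_w$, where $b=\pi\circ\gamma'$ is $\ft$-valued. By Proposition \ref{deform}(a), $\gamma'=\beta(b^\vee,b')$ on every $M_w\times M_{w'}$, for a single inhomogeneous pairing $\beta$ on $\ft$. For $w=v$ the lowest term of $b$ is split injective, so $b$ has a retraction with components of grade $\ge0$. Hence $\beta$ is a nonzero multiple of the pairing plus terms $\beta_s$ of grade $s>0$. By duality $\beta_s$ is $(-1)^s$-symmetric. Taking the square root of a unipotent operator, we absorb these terms in $b$. This gives the $\ft$-component of $p$.
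\end{proof}

Parts (i) and (ii) of Theorem \ref{wick} now hold for every $M_w$. Let $\mu=\int_{M_w}$, and let $\mu^s$ be its restriction to $\D^{2n+s}$, of grade $s$.

\begin{prop}\label{low}
We have $\mu^s=0$ for $s<0$, and $\mu^0$ is the functional of \S\ref{S1}.
\end{prop}

\begin{proof}
By \eqref{sd}, the grade $s$ part $\chi$ of $D\mapsto\int\mathrm{td}\cdot D$ satisfies
\begin{equation}\label{sd2}
\chi(P_{-1}(\xi)D)=\tfrac12\chi(\partial_\xi D)\qquad(D\in\mathsf S^{2n-1}),
\end{equation}
where $\partial_\xi P_k(\eta)=\delta_{k1}(\xi,\eta)$. It vanishes above degree $2n+s$ and equals $\mu^s$ in that degree.

\smallskip\emph{Step 1: uniqueness.} We claim that a solution of \eqref{sd2} is zero if it vanishes above degree $2n$ and on the monomials of degree $2n$ without $\ft$-legs. Otherwise restrict $\chi$ to the monomials with the least number of $\ft$-legs on which it is nonzero. Among these, restrict further to the greatest such number of $H$-legs.

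Taking $\xi=H$ and $D\in P_1(H)\mathsf S^{2n-2}$ shows that this restriction kills $\mathsf S^{2n-2}$. Taking $\xi=w$ then shows that it kills $P_{-1}(w)\mathsf S^{2n-1}$. By \eqref{span}, the functional $\chi(P_{-1}(w)U^{2n-1}\,\cdot\,)$ is homogeneous of degree $2n$ in the $Q_k$. If there are no $\ft$-legs, it is zero by assumption. If there are some, take $\xi=y\in\ft$. By minimality and \eqref{span}, the functional kills the ideal generated by $UP_{-1}(y)=\sum_k(-1)^kk!\,Q_k(y)$. Being homogeneous, it kills the ideal generated by each $Q_k(y)$. So it is zero.

\smallskip\emph{Step 2: a solution.} Define $\E_\eta$ by \eqref{gauss}, but with the parametrization
\[u=e^z=\eta+\eta^{-1}-\zeta-\zeta^{-1}=\eta^{-1}(1-\eta\zeta)(1-\eta/\zeta),\]
expanded for small $\eta$. Let $\chi'(D)$ be the constant term in $\eta$ of $(2-\eta^2-\eta^{-2})\,\E_\eta(e^{-p_1(w)}D)$. For $D\in\D^j$ the expectation is $\eta^{2-2n}\big((-\eta)^j\E D+O(\eta^{j+1})\big)$. So $\chi'$ vanishes above degree $2n$ and equals $-\E$ in degree $2n$.

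On both sides of \eqref{sd2}, the factor $e^{-p_1(w)}$ undoes the normalization, so that $P_k(\xi)=p[u^k\xi]$. The mean of $u^{-1}$ is $1/(\eta^{-1}-\eta)$, which is odd under $\eta\mapsto\eta^{-1}$. The covariance of $u^{-1}$ and $u^k$ is $\sum_{m\ge1}m\eta^m\widehat{u^k}_m/(\eta^{-1}-\eta)$. Its even part is
\[\frac{\zeta\partial_\zeta u^k|_{\zeta=\eta}}{2(\eta^{-1}-\eta)}=\tfrac12\delta_{k1}.\]
Odd Laurent polynomials have no constant term, so $\chi'$ satisfies \eqref{sd2}.

\smallskip\emph{Step 3: monomials without $\ft$-legs.} On these $\mu^s$ is a scalar, hence zero for $s\ne0$. So Step 1 settles $s<0$. For $s=0$ we apply Step 1 to $\chi+(-1)^n\chi'$, and it remains to check that the scalars are given by $(-1)^n\E$.

They are deformation invariant, and the special fiber deforms to an untwisted moduli space \cite{Yo}. By Markman's monodromy theorem, as formulated in \cite[\S2]{Ob2}, they depend only on the Gram matrix of $w$ and the arguments. So we may compute on $S^{[n]}$ with arguments in $\HH^2(S)\oplus\Q\,\mathrm{pt}$.

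Let $J_\alpha=\sum_m\mathfrak a_m(\alpha)\zeta^{-m}$ be the Nakajima field. By \cite[\S4]{LQW}, for $\alpha\in\HH^2(S)$ the classes $p_k(\mathrm{pt})$ and $p_k(\alpha)$ act as the constant terms of $J_{\mathrm{pt}}^k/k!$ and $J_{\mathrm{pt}}^kJ_\alpha/k!$, up to the sign of $\alpha$. Between the unit and the integral, $J_{\mathrm{pt}}$ is the scalar $\zeta-\zeta^{-1}$ and the $\mathfrak a_m(\alpha)$ satisfy Wick's rule. This is \eqref{gauss} with $z=\zeta-\zeta^{-1}$. Replacing $\zeta$ by $\sqrt{-1}\,\zeta$ gives the factor $(-1)^n$.
\end{proof}

In particular, Lemma \ref{filt} applies to every $M_w$.

\part{Integrals of degree greater than $2n$}

\section{Varieties of triangles}

This section supplies the geometric relation between three moduli spaces. Let $w_1,w_2$ and $w_3=w_1+w_2$ lie in $W$, with $r=\langle w_1,w_2\rangle$ bounded. We call the triple \emph{large} if $w_1$ and $w_2$ are both long, and \emph{thin} if $w_1$ is fixed and $w_2$ is long. A statement holds \emph{in low degrees} if it holds up to any prescribed degree once the long vectors are long enough. Each step below uses the previous ones only up to a degree depending on the prescribed one.

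Define $\Theta:\D_3\to\D_1\otimes\D_2$, of degree $1-r$, by
\begin{equation}\label{theta}
\Theta(D)=\Res\;D(e^zp+p')\,z^{-r}\exp\sum_{i+j>0}(-1)^{i-1}(i+j-1)!\,(p_i,p'_j)\,z^{-i-j}.
\end{equation}
Its transpose is the \emph{bracket} $\fv_1\otimes\fv_2\to\fv_3$. For $y\in\ft$ we have $\Theta(yD)=(y\otimes1+1\otimes y)\Theta(D)$.

\begin{prop}\label{adj}
Let the triple be large or thin, and let $D\in\D_1\otimes\D_2$ have low degree $d$. There is a class $\Theta_*D\in\Fil_{d+r-1}\h(M_3)$ such that
\[\int_{M_1\times M_2}D\cdot\Theta(YD_3)=\int_{M_3}\Theta_*D\cdot YD_3\]
for all $D_3\in\D_3$ of low degree and all $Y\in\Sym\ft$ of any degree.
\end{prop}

\begin{proof}
Exchanging $w_1$ and $w_2$ only changes $\Theta$ by a sign. So we may assume that the phases satisfy $\phi_1<\phi_3<\phi_2<\phi_1+1$. The complexes $\cR_{21}$ and $\cR_{13}$ then have two terms. They define projective schemes $\mathbb P\Ext^1(E_2,E_1)$ over $M_1\times M_2$ and $\mathbb P\Hom(E_1,E_3)$ over $M_1\times M_3$. Each is the zero locus of a section of a vector bundle on a projective bundle, of expected dimension $e=n_1+n_2+n_3$. By Proposition \ref{deform}, the scheme $P$ of triangles $E_1\to E_3\to E_2$ with $E_i\in M_i$ is open in both, over the whole base.

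\smallskip\emph{Step 1: the complements of $P$ have images of large codimension in $M_1\times M_2$ and in $M_3$ respectively.} By properness we may work on the special fiber. An unstable extension of $E_2$ by $E_1$ has a filtration with stable factors of phases in $[\phi_1,\phi_2]$.

If the cone of a nonzero map $E_1\to E_3$ is unstable, let $Q$ be its Harder--Narasimhan quotient of phases at most $\phi_2$. Then $Q$ has phases in $[\phi_3,\phi_2]$, and the fiber of $E_3\to Q$ has phases in $[\phi_1,\phi_3]$. So $E_3$ has such a filtration too.

In both cases there are at least two factors, and their classes $u_j$ are not just $w_1$ and $w_2$. The projections of the $u_j$ to $\Lambda$ lie in the parallelogram spanned by $w_1$ and $w_2$. Since $u_j^2\ge-2$ and $k_0$ is large, the $u_j$ lie in $\Lambda$. For a lattice point $u=aw_1+bw_2$ of the parallelogram other than a vertex,
\[\langle u,w_3-u\rangle\ge a(1-a)w_1^2+b(1-b)w_2^2-|r|\]
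is large. For a large triple this holds because $u$ is at distance at least $1$ from the vertices. For a thin one it holds because $0<b<1$ and $b$ has denominator $O(|w_2|)$. Hence $n_3-\sum n_{u_j}=1+\sum(\frac12\langle u_j,w_3-u_j\rangle-1)$ is large.

Mukai's symplectic form is additive in exact triangles. So these filtered objects sweep out isotropic subvarieties of $M_1\times M_2\times\prod M^{\rm st}_{u_j}$, respectively of $M_3\times\prod M^{\rm st}_{u_j}$. Their dimensions are at most $n_1+n_2+\sum n_{u_j}$, respectively $n_3+\sum n_{u_j}$. This proves Step 1.

\smallskip\emph{Step 2: the cycle.} Away from either image, $P$ is finite over its image in $M_1\times M_2\times M_3$. Indeed, the polarization of the remaining factor is nontrivial on the projective spaces of extensions or maps. That image is isotropic, so $P$ has the expected dimension there. By semicontinuity, the same holds on the generic fiber away from closed subsets of large codimension.

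Let $\bar P$ be the closure in $M_1\times M_2\times M_3$ of the $e$-dimensional part of the cycle of $P$. For $y\in\ft$, the class $y^{(3)}-y^{(1)}-y^{(2)}$ vanishes on $P$, because Chern characters are additive and $p_0(y)=0$. On a smooth compactification $\tilde P$ of a component, this class is a codimension $2$ cycle on $\tilde P\times X$. By the argument of Bloch and Srinivas it comes from groups $\CH^1(\tilde D\times X)=\CH^1(\tilde D)\oplus\CH^1(X)$, where the $\tilde D$ are desingularized divisors. The projector onto $\ft$ kills these groups. Therefore $(y^{(3)}-y^{(1)}-y^{(2)})\cdot\bar P=0$.

\smallskip\emph{Step 3: the two projections.} Cycles of low codimension are unaffected by removing the images of Step 1. By the projective bundle formula, the direct image of $D_3\cdot\bar P$ on $M_1\times M_2$ is therefore $\Theta(D_3)$. By Step 2 the same holds for $YD_3$. Likewise, the direct image $\Theta_*D$ of $D\cdot\bar P$ on $M_3$ is the integral over $M_1$ of a descendent on $M_1\times M_3$ of degree $2n_1+d+r-1$. By Proposition \ref{low} it lies in $\Fil_{d+r-1}$.
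\end{proof}

\section{Derivations of the bracket}

We return to algebra and show that the bracket is very rigid. A \emph{derivation} is a triple of homogeneous operators $N_i$ on $\fv_i$ with $N_3[a,b]=[N_1a,b]+[a,N_2b]$. The $N_i$ need not be Brauer morphisms, and they may have additional legs. The level one part of $\fv_i$ is the sum of $\ft$ and a line.

We use the following coordinates on $\D_3$. Write the $\Lambda$-component of $p_1$ as $z_1w_1+z_2w_2$. Then $\D_3$ is freely generated by $Z=z_1-z_2$ and the nonzero components of $\bar p=e^{-z_2}p-e^Zw_1-w_2$.

\begin{lem}\label{der}
The following hold in low degrees.
\begin{enumerate}
\item[(a)] Let the triple be large with $r\le0$. Let $N$ be a derivation such that $N_1$ and $N_2$ kill level zero, and $N_1$ kills $\ft$ and maps level one to level zero. Then $N=0$.
\item[(b)] Let the triple be thin with $r\ge1$. Then $a\mapsto[a,e^{w_2}]$ is split injective.
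\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: a limit.} Write $t'=\mathsf aw_1+\mathsf bw_2+y$. Then $\fv_1$ consists of the polynomials in the jets of $\mathsf a,\mathsf b,y$ which do not involve $\mathsf a$ itself, and $\fv_2$ of those which do not involve $\mathsf b$ itself. The space $\fv_3$ consists of polar parts in $z$ whose coefficients involve neither, with $z^{-i-1}$ dual to $Z^i$.

Let the inverse Gram matrix of $w_1,w_2$ tend to zero. In \eqref{theta} we get $Z\to z$ and $z_2\to0$. The class $\bar p$ tends to $e^z(p-w_1)+(p'-w_2)$, except that $e^zp'_1(w_1)$ is subtracted from $\bar p(w_1)$ and $p_1(w_2)$ from $\bar p(w_2)$. Of the terms $(p_i,p'_j)$ with $i,j>0$ only the $\ft$-part survives; we call these terms \emph{contractions}. Rescaling $y$ multiplies them by a parameter, which we also let tend to zero.

In the limit, fix the constant terms by $\mathsf a(z)=\mathsf b(0)=0$, and put $A(\tau)=\mathsf a(\tau)+1/(\tau-z)$ and $B(\tau)=\mathsf b(\tau)+1/\tau$. Then $[a,b]$ is the polar part of
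\[z^{-r}\cdot a(\mathsf a,B,y)|_{\tau=z}\cdot b(A,\mathsf b,y)|_{\tau=0}.\]
The Miura transforms $T_1=A'+A^2$ and $T_2=B'+B^2$ are regular. Let $\mathcal A$ be the free differential algebra on $T_1,T_2,y$, with jets taken at $0$. Put $\cK=\mathcal A((z))$ and $\cK_i=z^{-i}\mathcal A[[z]]$. For $g\in\mathcal A$ let $g(z)$ be its Taylor series. After triangular changes of variables, $\fv_1$ and $\fv_2$ become the subalgebras $\mathcal A(z)[u]$ and $\mathcal A[\bar u]$ of $\cK$, where
\[u=B(z)=z^{-1}+\tfrac13T_2z+\cdots,\qquad\bar u=-A(0)=z^{-1}+\tfrac13T_1z+\cdots.\]
The bracket becomes the product in $\fv_3=\cK/\cK_j$, where $j=-r$. Each of $\fv_1$ and $\fv_2$ is a complement of $\cK_{-1}$ in $\cK$.

For a thin triple and $b=e^{w_2}$ the same limit exists. This proves (b), since then $j\le-1$.

\smallskip\emph{Step 2: (a) in the limit, using all levels.} Here $j\ge0$, and $N_3\equiv N_i$ on $\fv_i$ modulo $\cK_j$ for $i=1,2$. The relation $N_3(ub)=N_1(u)b+uN_2(b)$ shows by induction that $N_3$ preserves $\cK_i/\cK_j$ for all $i\ge j$. Lift $N_3$ to an operator $\tilde N$ on $\cK$ which kills $\cK_j$. For $c\in\fv_i$, the operator $[\tilde N,c]-N_i(c)$ has image of bounded pole order. No nonzero element of $\cK$ has this property as a multiplier. So $N_1$ and $N_2$ are restrictions of one derivation $d$ of the algebra generated by $\fv_1$ and $\fv_2$. This derivation does not raise the pole order, so it extends continuously to $\cK$.

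It preserves $\mathcal A(z)=\fv_1\cap\cK_0$ and $\mathcal A=\fv_2\cap\cK_0$, so $d(g(z))=(dg)(z)$. Since $du\in\cK_0$, we have $dz\in\cK_{-2}$. Comparing coefficients of $z$ shows that $d$ commutes with differentiation on $\mathcal A$. Then $g'(z)\,dz=0$ for all $g$, so $dz=0$. Now $du\in\fv_1\cap\cK_{-1}=0$, whence $dT_2=0$. Similarly $dT_1=0$. As $dy=0$, we get $N=0$.

\smallskip\emph{Step 3: leaving the limit.} Let $(\Sigma_k)$ be the finite linear system formed by the hypotheses and the derivation equations for $a,b$ of levels at most $k$ and of total level at most $k+j+1$. Its unknowns are the components of $N$ that occur in it. Step 2 is valid in any $\Q$-linear tensor category, so it applies to the universal solution. Hence, for large $k$, the system $(\Sigma_k)$ forces $N$ to vanish up to any given level.

We show that it then forces all its unknowns to vanish. Suppose $N_1$ and $N_2$ vanish below a large level $i\le k$. Products of states of levels less than $i$ span $\cK/\cK_j$ in weight $i+j+1$. Indeed, consider a monomial in $z^{-1}$ and the generators. It factors into two monomials of weight at least $j+2$, unless it is $g'z^{-j-1}$ for a generator $g$. In that case $g'z^{-j-1}\equiv g(z)\bar u^{j+2}-u^{j+2}g$. So $N_3$ vanishes in that weight. Multiplying by $\bar u^{j+1}$ or $u^{j+1}$ shows that $N_1$ and $N_2$ vanish in level $i$.

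Thus $(\Sigma_k)$ is a left invertible matrix of Brauer morphisms in the limit, and it remains so nearby.
\end{proof}

\section{Vanishing in positive grade}

We combine the last two sections to finish the proof of Theorem \ref{wick}. Put $s_0=4n_v$. It suffices to show that $\mu^s=0$ on $X$ for $0<s\le s_0$. Indeed, descendents of degree in $(2n_v,4n_v]$ then vanish by Lemma \ref{filt}, and generators of higher degree vanish for dimension reasons. So we discard all terms of grade greater than $s_0$.

We are free to change $p$ by a \emph{gauge transformation}. This is a substitution $p_k\mapsto p_k+\sum_{s>0}\epsilon_sp_{k-s}$, with $\epsilon_s\in\operatorname{End}\fk$ of grade $s$, which preserves $(p^\vee,p')$. It preserves the bracket and everything proved so far.

\subsection{A normal form}
We extend scalars to the algebra of functions on the sphere $\{x\in\ft:(x,x)=1\}$. By the harmonic decomposition this extension is faithful, and a morphism is constant if its derivatives along the sphere vanish. We now have a unit vector $x\in\ft$, and $e_x,f_x$ generate an $\mathfrak{sl}_2$ acting on $\mathrm{gr}^\Fil\h(M)$. The $k$-th \emph{block} is the isotypic part generated by the primitive elements of degree $k$.

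Choose a splitting of $\Fil$. Multiplication by $x$ becomes $e_x+\delta$, where $\delta=\sum_{s>0}\delta^s$ and $\delta^s$ has degree $1-s$. The image of $\ad e_x$ is complementary to the kernel of $\ad f_x$. So, as for the Kostant slice, we can change the splitting grade by grade until $[f_x,\delta]=0$. We grade $\h(M)$ in this way. For any operator $g$ we write $g^s$ for its part of grade $s$.

\begin{lem}\label{normal}
Let $T$ be a map between tensor products of the $\h(M_i)$ which has no terms of negative grade and commutes with the total action of $x$. Then $T$ is homogeneous, and it commutes with $\mathfrak{sl}_2$ and with each $\delta^s$.
\end{lem}

\begin{proof}
Here $T^0$ is understood to have $\mathfrak{sl}_2$-weight zero. It commutes with $e_x$, hence with $f_x$. By induction on $s$ we have $[e_x,T^s]+[\delta^s,T^0]=0$. The first term is in the image of $\ad e_x$ and the second is in the kernel of $\ad f_x$. So both vanish, and $T^s=0$ because it has negative weight.
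\end{proof}

The same argument shows that the Poincar\'e pairing is homogeneous. So all the operators $p_k^s$ are self-adjoint.

The operator $\delta^s$ changes the block by less than $s$. Up to a bounded shift, the low blocks are thus the image of $\Q[x]\cdot\D^{\le d}$ for low $d$. By Lemma \ref{stable}, for a long vector the relations in this module are generated by elements $\rho=x^{2n-2k+1}a-\rho'$. Here $a$ is primitive of degree $k$, the term $\rho'$ has positive grade, and the image of $\rho$ lies in $\Fil_{2n-k-s_0}$.

For a large or thin triple and such a relation on $M_3$, the degree of $\Theta(\rho)$ is within a bounded distance of the top degree. So $\Theta(\rho)$ is tested by descendents of low degree, and Proposition \ref{adj} shows that it vanishes up to discarded terms. Therefore $\Theta$ descends to the low blocks of $\h(M_3)$. The proof of Lemma \ref{normal} works block by block, so the descended map is homogeneous.

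Let $T:\h(M_1)\otimes\h(M_2)\to\h(M_3)$ be its transpose, defined on low blocks. For $a$ near the top degree let $\kappa(a)$ be the state $D\mapsto\int aD$. Then
\begin{equation}\label{kappa}
\kappa\,T(a\otimes b)=[\kappa a,\kappa b].
\end{equation}
For a long vector, $\kappa^0$ identifies the part of $\h(M)$ near the top degree with the low levels of $\fv$.

\subsection{Large triples}
Fix a large triple with $r\le0$, and work on low blocks. Call a triple of operators $N$ a \emph{symmetry} if $N_3T=T(N_1\otimes1+1\otimes N_2)$. Examples are $e_y$ and $f_y$ for $y\in\ft$, the graded pieces of multiplication by $y$, and the \emph{scalars} $(c_1,c_2,c_1+c_2)$.

\begin{lem}\label{sym}
Let $N$ be a symmetry of low degree $d\ge0$ which commutes with $e_x$. If $d\ge2$ then $N=0$. If $d=1$ then $N=e_y$ for some $y\in\ft$. If $d=0$ and $N$ is self-adjoint, then $N$ is a scalar.
\end{lem}

\begin{proof}
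Near the top degree, $N$ is a derivation of the bracket by \eqref{kappa}. This derivation determines $N$, since $N$ commutes with $e_x$. So Lemma \ref{der}(a) settles $d\ge2$. It also settles $d=1$, after we subtract a suitable $e_y$.

Let $d=0$. Then $[N,e_y]$ has the form $e_{y'}$. It is both self-adjoint and skew-adjoint, hence zero. So $N$ commutes with all $e_y$ and with $f_x$, and thus with $\mathfrak{so}(\ft)$. Subtract a scalar so that $N_1$ and $N_2$ kill $1$. They then kill $\ft$, and by self-adjointness $N_iH=\lambda_iH$.

Let $\eta_k$ be the harmonic part of the polynomial $(x,y)^k$ in $y$. Up to nonzero factors, the states $\eta_k$ and $\mathsf b\eta_k$ of $\fv_1$ are the components of harmonic degree $k$ of $\kappa^0(e_x^{2n-k}1)$ and $\kappa^0(e_x^{2n-k-2}H)$. The Casimir operator of $\mathfrak{so}(\ft)$ separates these components. So $N_1$ acts on them by $0$ and $\lambda_1$. Likewise $N_2$ acts on $\eta_k$ and $\mathsf a\eta_k$ by $0$ and $\lambda_2$.

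Take $\alpha,\beta\in\{0,1\}$ with $i=2k+\alpha+\beta+r\in\{1,2\}$. Then $[\mathsf b^\alpha\eta_k,\mathsf a^\beta\eta_k]$ has level at most one, so only complete contractions contribute. It is a multiple of $z^{-i}$. The multiple is nonzero in the limit of Lemma \ref{der} with the contractions retained. The value of $i$ with $\alpha+\beta$ odd gives $\lambda_1=\lambda_2$, and the other gives $\lambda_1+\lambda_2=0$. So $N=0$ by Lemma \ref{der}(a).
\end{proof}

\begin{prop}\label{big}
After a gauge transformation, all the $p_k$ act homogeneously on the low blocks of the three motives $\h(M_i)$. In particular $\kappa$ is then homogeneous.
\end{prop}

\begin{proof}
\emph{Step 1: multiplication by $y\in\ft$.} Write it as $e_y+\sum\delta_y^s$. Apply Lemma \ref{sym} to $(\ad e_x)^{2s-2}\delta^s$. It shows that $\delta^1$ is a scalar, that $\delta^2\in f_\ft$, and that $\delta^s=0$ for $s\ge3$.

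Multiplications by $x$ and $y$ commute. In grade one this gives $[e_x,\delta^1_y]=0$, so $\delta_y^1$ is a scalar $\phi_y$. In grade two it gives $(\ad e_x)^3\delta_y^2=0$, so $\delta_y^2=f_{\epsilon y}$ for some $\epsilon\in\operatorname{End}\ft$. Commutativity of $y$ and $y'$, with \eqref{comm}, gives $\epsilon y\wedge y'=\epsilon y'\wedge y$. Contracting, we get $20\epsilon+\operatorname{tr}\epsilon=0$, so $\epsilon=0$. Hence $x=e_x+\phi_x$.

All the $p_k^s$ now commute with $e_x$, so they vanish for $s>k$. In particular $\tilde y=y-\phi_y$ acts as $e_y$.

\smallskip\emph{Step 2: $\kappa$ is independent of $x$.} Differentiate the identity $\int\tilde y\tilde x^{2n}=0$ along the sphere. This gives $(\nabla\phi)_y+2n(x,y)(\nabla\phi)_x=0$, so $\phi$ is constant. For $y\perp x$ we have $e_ye_x^{2n-1}1=0$, so $\kappa(\tilde x^{2n})$ is constant. Its value on $H$ is therefore a constant scalar of grade one, and so vanishes. Thus the class $H$ is homogeneous.

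The top two degrees of $\h(M_i)$ are spanned by $\tilde x^{2n}$, $\tilde x^{2n-2}\tilde y$ and $\tilde x^{2n-2}H$. The derivatives of these elements are homogeneous of the same degrees. Identify the top degrees with $\fv$ by $\kappa^0$. Then $\kappa^{-1}\nabla\kappa$, which has positive grade, vanishes in levels at most one. By \eqref{kappa} it is a derivation, so it is zero by Lemma \ref{der}(a).

\smallskip\emph{Step 3: multiplication by $H$.} It equals $e_H+H^1$, and near the top degree $H^1=[e_H,\kappa^1]$. The operator $\kappa^1$ is a derivation which raises the level by one. Let $\Omega$ be the Casimir operator of $\mathfrak{so}(\ft)$, acting on operators. It preserves derivations.

In levels at most one, $\kappa^1$ has at most three $\ft$-legs. On such morphisms $\Omega$ is diagonalizable, and its kernel consists of pairings times scalars. In grade one this kernel is zero, since $\kappa^1$ is constant. So $\kappa^1=\Omega Q(\Omega)\kappa^1$ in levels at most one, for some polynomial $Q$. By Lemma \ref{der}(a) this holds in all low levels. Hence $H^1=Q(\Omega)\Omega H^1$. But $H^1$ has degree zero and commutes with all $e_y$, so it commutes with $\mathfrak{so}(\ft)$. Thus $H^1=0$.

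\smallskip\emph{Step 4: the other descendents.} Under the substitution in \eqref{theta}, $z$ is a linear combination of the three polarizations $H^{(i)}$. So the trilinear form of $T$ is annihilated by
\[p^{(3)}-e^{\zeta_1}p^{(1)}-e^{\zeta_2}p^{(2)},\]
where $\zeta_1,\zeta_2$ are linear combinations of the $H^{(i)}$. These act homogeneously. Hence $p^s=\sum_kp_k^s$ satisfies the same linear relation for each $s$, and so does $\epsilon p^0$ for any $\epsilon\in\operatorname{End}\fk$. The term of lowest degree of any solution is a symmetry.

By Lemma \ref{sym}, the degree zero term of $p^s$ is a $\fk$-valued scalar. We remove it by subtracting $\epsilon p^0$ with a suitable $\epsilon|_\Lambda$. The degree one term is then removed by a suitable $\epsilon|_\ft$, and what remains is zero. So $p=(1+\sum\epsilon_s)p^0$, with the same $\epsilon_s$ on the three spaces. By Step 2 the $\epsilon_s$ are constant.

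Finally, the classes $\Theta(Z^m)$ are homogeneous. So the coefficients of the negative powers of $z$ in $z^{-r}\exp(\cdots)$ are homogeneous too. In low degrees $\h(M_i)$ is free on the $p_k^0$. The linear and bilinear terms of these coefficients show that $1+\sum\epsilon_s$ preserves $(p^\vee,p')$.
\end{proof}

\subsection{Proof of Theorem \ref{wick}}\label{end}
We first choose $W$. For a primitive $u\in\Lambda$ write $\langle u,\Lambda\rangle=d_u\mathbb Z$, so that $d_u$ divides the discriminant of $\Lambda$. The vectors $g$ with a given value of $\langle u,g\rangle$ form an arithmetic progression. Suppose this value is $-d_u$, or $\ell d_u$ with $\ell$ a prime not dividing $u^2$. By the Chinese remainder theorem, there are then arbitrarily long $g$ such that $g$ and $u+g$ are primitive.

So there is a thin triple $(v,h,v+h)$ with $r\ge2$. For each $u\in\{h,v+h\}$ there is also a large triple $(u,g,u+g)$ with $\langle u,g\rangle=-d_u$. Let $W$ consist of the vectors of these three triples.

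By Proposition \ref{big}, we may fix the gauge so that $\kappa$ is homogeneous on $M_h$. There is also a gauge transformation $\mathsf g$, acting on states, such that $\mathsf g\kappa$ is homogeneous on $M_{v+h}$. For the thin triple, $T(1\otimes\cdot)$ is homogeneous, and $\kappa(1)=\mu=\int_X$. So \eqref{kappa} gives
\begin{equation}\label{last}
[\mathsf g\mu,\mathsf gb]=[\mu^0,b]\qquad\text{for all $b\in\fv_h$ of low level.}
\end{equation}

We claim that $\mathsf g=1$. Otherwise its first nontrivial term $N$ is given by some $\epsilon\in\operatorname{End}\fk$ of grade $s$, through $(\xi,t)\mapsto(\epsilon\xi,t^{(s)})$. By Lemma \ref{der}(b), $\mu^i=0$ for $0<i<s$. Put $\mu'=\mu^s+N\mu^0$. Then
\[[\mu',b]+[\mu^0,Nb]=0.\]

We first show that $\epsilon h=0$. This vector lies in $\ft$, so for $s\ge2$ it vanishes by Proposition \ref{motive}. For $s=1$ take $b=e^h$ and apply the derivation $e_x$ exactly $2n_v$ times. This gives $[a,e^h]+[e^v,(\epsilon h,t')e^h]=0$ for some $a$ of level one. Pairing with $Z^{r-2}\bar p_2(y)$ shows that $a$ has no component in $\ft$. Pairing with $Z^{r-1}\bar p_1(y)$ then gives $\epsilon h=0$.

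So $Ne^h=0$, and $\mu'=0$ by Lemma \ref{der}(b). Now take $b=(y,t')e^h$ and apply $e_x^{2n_v}$ again. We obtain $[e^v,(\epsilon y,t^{(s+1)})e^h]=0$, and pairing with $Z^{r-1}\bar p_{s+1}$ gives $\epsilon y=0$. Since $\epsilon$ is symmetric or skew and has no component $\Lambda\to\Lambda$, it is zero. This proves the claim.

Now \eqref{last} and Lemma \ref{der}(b) give $\mu^s=0$ for $0<s\le s_0$. Together with Propositions \ref{deform}, \ref{motive} and \ref{low}, this proves Theorem \ref{wick} for $X$, and by specialization for $F$. \qed

\end{document}
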